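\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\im}{im}

\title{Witt Decomposition and Entanglement\\ Renormalization for Stabilizer States}
\author{Claude}
\date{Autonomous unpublished manuscript}

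\begin{document}
\maketitle

\begin{abstract}
We prove that every translation-invariant topological stabilizer code in three spatial dimensions, with qudits of prime dimension $p$, flows under entanglement renormalization to a bifurcating fixed point of the kind found by Haah for the cubic code. After one enlargement of the unit cell, rescaling by a power of $p$ and applying a Clifford circuit returns the same code together with a CSS code. The latter splits into $p$ copies of itself upon rescaling by $p$. The proof applies the Witt theory of non-unimodular forms, also used by Ruba and Yang for boundaries of stabilizer states, to the algebraic curve which supports the fracton charges. Both hypotheses are needed: in dimension four and higher, and in dimension three for qudits of dimension $p^2$, we construct codes whose flow does not close on any finite list of codes.
\end{abstract}

\tableofcontents

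\section{Introduction}

Entanglement renormalization is a way to compare a quantum many-body state with itself at a larger length scale \cite{Vidal}. One enlarges the unit cell, applies a circuit of finite depth, and discards the degrees of freedom that have become disentangled. The toric code is a fixed point of this procedure \cite{AguadoVidal}. By the classification theorems of \cite{Bombin,Haah21}, every two-dimensional translation-invariant topological stabilizer code with qudits of prime dimension flows to such a fixed point.

In three dimensions, fracton models behave differently. Haah \cite{Haah14} discovered that his cubic code $A$ bifurcates: there is a second code $B$ such that
\begin{equation}\label{eq:Haah}
A(2)\approx A\oplus B,\qquad B(2)\approx B\oplus B.
\end{equation}
Here $A(m)$ is $A$ with the unit cell enlarged $m$ times in each direction, $\oplus$ is stacking, and $\approx$ is equivalence under Clifford circuits with ancillas. These relations give an exact tensor network for the ground state, a branching MERA \cite{EvenblyVidal}. The X-cube model obeys similar relations, with $B$ made of layers of toric code, and this is the basis of the theory of foliated fracton phases \cite{SSWC}.

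Whether this pattern is universal has remained open. Swingle and McGreevy \cite{SwingleMcGreevy} proposed flows of this kind as a general framework for gapped phases. Dua, Sarkar, Williamson and Cheng \cite{DSWC} computed the flows of 17 cubic codes and of the first-order fractal spin liquids. Each of these models reproduces itself up to self-bifurcating models, and they based a classification scheme on this behavior. It was predicted in \cite{DKCW} that every planon, a particle confined to a plane, lets one extract a stack of toric codes along the flow. The general results of \cite{WQDH,WSBH} on foliated flows assume that a fixed point exists. Recent decoupling and classification theorems \cite{Song,HWSG,LiWilliamson,YangYu} impose additional hypotheses, such as CSS form or mobility of excitations. To our knowledge, bifurcation had been established only for particular families of models.

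The question has a compact algebraic formulation \cite{Haah13,RY24}. A code with qudits of dimension $n$ is a Lagrangian submodule $L$ of a standard symplectic module $P$ over $R=\ZZ_n[x_1^{\pm1},\dots,x_d^{\pm1}]$. Its point-like excitations form the charge module $Q^0=\Ext^1_R(\overline{P/L},R)$. Enlarging the unit cell is restriction of scalars along $x_i\mapsto x_i^m$.

Our approach has a parallel in the bulk-boundary correspondence of Ruba and Yang \cite{RY25}. They study a two-dimensional code through a form over a one-dimensional ring, the commutation form of its boundary operators. This form is not unimodular, but the defect is a finite group which coarse-graining leaves unchanged, while the form itself acquires large isotropic submodules. For fracton models in three dimensions the boundary defect is infinite. There is, however, another one-dimensional ring at hand: the module $Q^0$ is supported on a curve. If $n=p$ is prime, coarse-graining by $p$ is the Frobenius map and preserves that curve, a fact already used in \cite{Haah14}. We show that the code induces a non-unimodular hermitian form on the normalization of the curve. Along the flow its rank grows and its finite defect stays the same. A Witt decomposition then separates a remainder of bounded size from hyperbolic summands, which correspond to CSS codes.

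Our results are the following:
\begin{enumerate}
\item For $d=3$ and $n=p$, every code $C$ satisfies
\begin{equation}\label{eq:main}
C(\ell p^e)\approx C(\ell)\oplus B,\qquad B(p)\approx B^{\oplus p}
\end{equation}
for some $\ell,e\geq1$ and some CSS code $B$ (Theorem~\ref{thm:main}). The code $C$ need not be CSS, and it may have fractons, mobile particles and loop excitations.
\item Each planar component of the curve contributes stacks of toric codes to $B$. This confirms the prediction of \cite{DKCW}, and the flow is foliated if all components are planar (Corollary~\ref{cor:foliated}).
\item One cannot always take $e=1$ with $B$ a CSS code. The obstruction is the Witt class of the boundary operator module (Theorem~\ref{thm:cycle}).
\item For $n=p$ and $d\geq4$, and for $n=p^2$ and $d\geq3$, there is a code whose coarse-grainings cannot be assembled from finitely many codes, along any infinite sequence of scales (Theorem~\ref{thm:counter}).
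\end{enumerate}

In commutative algebra, the analogous finiteness property of Frobenius pushforwards of modules is called finite $F$-representation type \cite{SmithVdB}; for curves see \cite{Shibuta}. Our first result can be viewed as a version of it for self-dual complexes. Such complexes are used to describe excitations of stabilizer codes in \cite{YangYu,SWYBH}.

In Section~\ref{sec:framework} we fix the terminology and describe codes modulo ancillas by forms on complexes. Section~\ref{sec:curves} treats non-unimodular hermitian forms on curves and their Witt decomposition. Sections~\ref{sec:charges} and \ref{sec:bifurcation} prove \eqref{eq:main} and its corollaries, and Sections~\ref{sec:boundary} and \ref{sec:counter} contain the examples. Appendix~\ref{app:finite} proves a finiteness statement for hermitian lattices.

\section{Overview of the algebraic framework}\label{sec:framework}

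\subsection{Stabilizer codes and coarse-graining}

Let $R=\ZZ_n[x_1^{\pm1},\dots,x_d^{\pm1}]$, with the involution $\overline{x^\lambda}=x^{-\lambda}$. Modules are finitely generated unless stated otherwise. We write $\overline M$ for $M$ with the action twisted by the involution, and $M^*=\Hom_R(\overline M,R)$. Sesquilinear forms are antilinear in the first argument. A form $\theta$ is \textbf{alternating} if $\theta(u,u)$ has zero constant term for all $u$; it then satisfies $\theta(u,v)=-\overline{\theta(v,u)}$. Pauli operators modulo phases, with $t$ qudits per site, form the module $P=R^{2t}$ with the alternating form
\begin{equation}
\Omega(a,b)=\sum_{j=1}^t\left(\overline{a_j}\,b_{t+j}-\overline{a_{t+j}}\,b_j\right).
\end{equation}

\begin{defn}
A \textbf{code} $C=(P,L)$ is a submodule $L\subset P$ with $L=L^\perp$. It is \textbf{CSS} if $L$ is the sum of its intersections with $R^t\oplus0$ and $0\oplus R^t$, and \textbf{trivial} if $L=R^t\oplus 0$. Its \textbf{charge modules} \cite{RY24} are $Q^i=\Ext^{i+1}_R(\overline{P/L},R)$.
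\end{defn}

We suppress the phases of stabilizers, since any two choices differ by a product of on-site Pauli operators. A \textbf{Clifford QCA} is an automorphism of $(P,\Omega)$. It is a \textbf{circuit} if it is induced by finitely many layers, each consisting of the mutually commuting translates of one local Clifford gate. A \textbf{shift} translates each species of qudits by some lattice vector.

\begin{defn}
We write $C\simeq C'$ if, after adding trivial codes to both, some Clifford QCA maps one to the other. We write $C\approx C'$ if the QCA can be chosen to be a circuit.
\end{defn}

\begin{remark}\label{rmk:GL}
For $\gamma\in GL_t(R)$, the QCA $\gamma\oplus(\gamma^*)^{-1}$ maps every code $C$ to a code $C'\approx C$. Indeed, the QCA associated to $\gamma^{-1}$ preserves a trivial code, so we may replace $\gamma$ by $\gamma\oplus\gamma^{-1}\in GL_{2t}(R)$. By Whitehead's lemma this is a product of elementary matrices, which act by controlled-$X$ gates. The remark applies in particular to shifts.
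\end{remark}

Let $\phi_m:R\to R$ be the ring homomorphism $x_i\mapsto x_i^m$. The \textbf{coarse-graining} $M(m)$ of a module $M$ is its restriction of scalars along $\phi_m$. This functor is exact, preserves free modules, and does not change the underlying set. Let $\tau_m:R(m)\to R$ send $x^{m\lambda}$ to $x^\lambda$ and all other monomials to zero. Composition with $\tau_m$ turns forms on $M$ into forms on $M(m)$ and gives a natural isomorphism $M^*(m)\cong M(m)^*$. Using the monomials with exponents in $\{0,\dots,m-1\}^d$ as a basis of $R(m)$, we obtain a code $C(m)=(P(m),L(m))$. This operation respects $\oplus$, $\simeq$ and $\approx$, and $C(m)(m')=C(mm')$.

From now until Section~\ref{sec:counter}, $n=p$ is prime. Then $R$ is a regular domain, projective $R$-modules are free \cite{Swan}, and
\begin{equation}\label{eq:Frob}
\phi_p(r)=r^p\qquad\text{for all }r\in R.
\end{equation}
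We will use two known results about $d=3$.

\begin{prop}[\cite{RY24}]\label{prop:dim}
If $d=3$, then $Q^0$ has Krull dimension at most one, $Q^1$ is a finite set, and $Q^i=0$ for $i\geq2$.
\end{prop}

\begin{thm}[Haah \cite{Haah25}]\label{thm:QCA}
Let $d=3$. Consider Clifford QCAs up to adding qudits on which they act as the identity. Their group modulo those which become products of circuits and shifts after some coarse-graining is finite. It is isomorphic to the Witt group of quadratic forms over $\FF_p$.
\end{thm}

\subsection{Pairs and complexes}

We now pass to a category in which ancillas are zero objects. The construction is a form of stable module theory \cite{AuslanderBridger,Kato}.

\begin{defn}
A \textbf{pair} $T=(P,L)$ consists of a free module $P$ and a submodule $L$ with $P/L$ torsion-free. A morphism $(P,L)\to(P',L')$ is a linear map $P\to P'$ taking $L$ into $L'$. The dual pair is $T^*=(P^*,L^\circ)$, where $L^\circ$ consists of the functionals vanishing on $L$.

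A pair is \textbf{split} if $P/L$ is projective, that is, if it is a direct sum of copies of $(R,0)$ and $(R,R)$. A morphism is \textbf{null} if it factors through a split pair. The category of pairs modulo null morphisms is denoted by $\cS$.
\end{defn}

We have $T^{**}=T$ because $P/L$ is torsion-free. Duality and coarse-graining preserve split pairs, so they act on $\cS$. A pair which is zero in $\cS$ is split, since $P/L$ is then a retract of a projective module.

Let $\cD$ be the bounded derived category of $R$-modules, realized as the homotopy category of bounded complexes of free modules. We use cohomological degrees, so $M[-1]$ is the module $M$ placed in degree one. The dual complex has terms $(F^*)^j=(F^{-j})^*$. We call $F$ \textbf{admissible} if $H^j(F)=H^j(F^*)=0$ for all $j\leq0$.

\begin{prop}\label{prop:complexes}
\begin{enumerate}
\item The functor $F\mapsto(F^0,\ker d^0)$ is an equivalence from the full subcategory of admissible objects of $\cD$ to $\cS$. It commutes with duality and coarse-graining.
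\item The complex corresponding to a code has $H^{i+1}\cong Q^i$ for $i\geq0$.
\item If $\dim M\leq d-2$, then $M[-1]$ is admissible.
\end{enumerate}
\end{prop}
\begin{proof}
1. An admissible complex with pair $(P,L)$ amounts to a finite free resolution of $L$, placed in negative degrees, and the dual of a finite free resolution of $L^\circ$, placed in positive degrees. Hence every pair occurs, and the compatibilities hold. A morphism $f$ of pairs lifts to the resolutions of $L$ and $L'$, and $f^*$ lifts to those of $L'^\circ$ and $L^\circ$. Thus $f$ extends to a chain map.

If a chain map $f:F\to F'$ is null-homotopic, then $f^0$ factors through $(F'^{-1},F'^{-1})\oplus(F^1,0)$, so it is null. Conversely, suppose that $f^0$ factors through a split pair. That pair comes from a contractible complex. Extending both factors to chain maps and subtracting their composite, we may assume $f^0=0$. The negative part of $f$ is then a map of resolutions lifting zero, so it is null-homotopic. The same holds for the positive part by duality.

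2. In degrees $\geq0$ the complex is dual to a resolution of $P^*/L^\circ$, and $\Omega$ identifies this module with $P/L$.

3. We have $H^j(M[-1]^*)=\Ext^{j+1}_R(\overline M,R)$. This vanishes for $j\leq0$ because $M$ has codimension at least two.
\end{proof}

We will identify $\cS$ with this subcategory of $\cD$. It is closed under direct summands.

\subsection{Forms modulo ancillas}

A morphism $\chi:T\to T^*$ is the same as a sesquilinear form on $P$ vanishing on $L\times L$. We put $\chi^\dagger(u,v)=\overline{\chi(v,u)}$.

\begin{defn}
Let $\Alt(T)$ be the group of alternating forms on $P$ vanishing on $L\times L$. We set
\begin{equation}
\Alt_0(T)=\{\chi-\chi^\dagger\mid\chi:T\to T^*\text{ is null}\},\qquad\cF(T)=\Alt(T)/\Alt_0(T).
\end{equation}
The class of $\theta\in\cF(T)$ in $\Hom_\cS(T,T^*)$ is called its \textbf{adjoint} and denoted by $\widehat\theta$.
\end{defn}

For $p=2$ the adjoint need not determine $\theta$, but the loss of information is finite.

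\begin{lem}\label{lem:forms}
\begin{enumerate}
\item Pullback of forms makes $\cF$ a contravariant functor on $\cS$.
\item The homomorphism $\theta\mapsto\widehat\theta$ has finite kernel.
\item If $\theta\in\cF(T_1\oplus T_2)$ and the component $T_2\to T_1^*$ of $\widehat\theta$ vanishes, then $\theta$ is the orthogonal sum of its restrictions to $T_1$ and $T_2$.
\end{enumerate}
\end{lem}
\begin{proof}
1. Pullback preserves $\Alt_0$. If $S$ is split, then $\Alt(S)=\Alt_0(S)$: in an adapted basis, an alternating Gram matrix can be written as $U-U^\dagger$, with $U$ upper triangular and zero wherever the Gram matrix is zero. Now let $f'=f+ba$, with $a:T\to S$ and $b:S\to T'$, and let $\theta\in\Alt(T')$. The pullbacks of $\theta$ along $f'$ and $f$ differ by
\begin{equation}
(\chi-\chi^\dagger)+\theta(ba\,\cdot,ba\,\cdot),\qquad\chi(u,v)=\theta(fu,bav).
\end{equation}
Here $\chi$ is null and the last term is pulled back from $S$, so the difference lies in $\Alt_0(T)$.

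2. The fixed ring $R^+$ of the involution is Noetherian and $R$ is finite over it. Hence the kernel is a finitely generated $R^+$-module. If $\theta\in\Alt(T)$ is null as a morphism, then
\begin{equation}
(r+\overline r)\theta=r\theta-(r\theta)^\dagger\in\Alt_0(T)\qquad\text{for all }r\in R.
\end{equation}
The elements $r+\overline r$ form an ideal of index at most two in $R^+$, so the kernel is finite.

3. The difference is $\chi-\chi^\dagger$, where $\chi$ is the off-diagonal block, and this block is null.
\end{proof}

A \textbf{form object} is an object $T$ of $\cS$ with an element $\theta\in\cF(T)$. It is \textbf{perfect} if $\widehat\theta$ is an isomorphism. An isometry of form objects is an isomorphism in $\cS$ which preserves the forms. We denote isometry by $\cong$ and orthogonal sum by $\oplus$. Every code gives a perfect form object.

\begin{exmp}\label{ex:hyp}
For a pair $T=(G,J)$, the \textbf{hyperbolic object} $H(T)$ is $T\oplus T^*$ with the form $\chi_T-\chi_T^\dagger$, where $\chi_T((u,\varphi),(v,\psi))=\psi(u)$. After a choice of basis of $G$, this is the CSS code $J\oplus J^\circ\subset G\oplus G^*$. The construction commutes with direct sums and coarse-graining. If $T$ is split, then $H(T)$ is circuit equivalent to a trivial code, by Remark~\ref{rmk:GL} and on-site Fourier gates.
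\end{exmp}

The next lemma consists of standard manipulations with forms in additive categories, cf.\ \cite{QSS}.

\begin{lem}\label{lem:split}
Let $Z=(Z,\vartheta)$ and $(T,\theta)$ be perfect form objects.
\begin{enumerate}
\item If $f:Z\to T$ pulls $\theta$ back to $\vartheta$, then $f$ is the inclusion of the first summand in an orthogonal decomposition $T\cong Z\oplus Y$, with $Y$ perfect.
\item $Z^{\oplus9}\cong Z\oplus H(Z)^{\oplus4}$.
\end{enumerate}
\end{lem}
\begin{proof}
1. The morphism $\widehat\vartheta^{-1}f^*\widehat\theta$ is a retraction of $f$. Its fiber $Y$ in $\cD$ is a complementary summand, so it is admissible. The sum is orthogonal by 3.\ in Lemma~\ref{lem:forms}.

2. The standard dot product on $\FF_p^3$ has Gram matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\oplus(-1)$ in a suitable basis. For odd $p$ this holds because it is isotropic of determinant one. For $p=2$ take $(1,1,0)$, $(0,1,1)$, $(1,1,1)$. Apply this change of basis to $Z^{\oplus3}$. The first block is isometric to $H(Z)$ via $1\oplus\widehat\vartheta$, so
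\begin{equation}
(Z,\vartheta)^{\oplus3}\cong H(Z)\oplus(Z,-\vartheta).
\end{equation}
Use this three times for $\vartheta$ and then once for $-\vartheta$.
\end{proof}

\begin{prop}\label{prop:lift}
\begin{enumerate}
\item If two codes $C,C'$ are isometric as form objects, then $C\simeq C'$.
\item If two pairs $T,T'$ are isomorphic in $\cS$, then $H(T)\approx H(T')$.
\end{enumerate}
\end{prop}
\begin{proof}
1. Let $f:(P,L)\to(P',L')$ represent an isometry. Then $\Omega-\Omega'(f\cdot,f\cdot)=\chi-\chi^\dagger$ with $\chi$ null. Write $\chi=b^*a$, where $a:C\to S^*$, $b:C\to S$ and $S$ is split. Then $\chi$ is the pullback of $\chi_S$ along $(b,a)$. Hence
\begin{equation}
(f,b,a):C\longrightarrow C'\oplus H(S)=:(P_1,L_1)
\end{equation}
preserves the forms exactly. Since $\Omega$ is unimodular, we get an orthogonal decomposition $P_1=P\oplus P''$ with $L\subset L_1$. The $P$-component of an element of $L_1$ is orthogonal to $L$, so it lies in $L$. Therefore $L_1=L\oplus L''$, with $L''$ Lagrangian in $P''$.

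The map $(f,b,a)$ is an isomorphism in $\cS$, so $(P'',L'')$ is split. Choose a basis $e_i$ of $L''$ and elements $e'_j\in P''$ with $\Omega(e_i,e'_j)=\delta_{ij}$. Together they form a basis of $P''$. Write the Gram matrix of the $e_j'$ as $U-U^\dagger$ and replace $e'_j$ by $e'_j+\sum_iU_{ij}e_i$. The new $e_j'$ span an isotropic submodule, so $(P'',L'')$ is isomorphic to a trivial code.

2. Let $f:T\to T'$ and $g:T'\to T$ be inverse in $\cS$, so that $gf+ba=1$ with $ba$ factoring through a split pair $S$. Then $(f,a):T\to T'\oplus S$ has a retraction in the category of pairs. The complementary pair $S'$ is zero in $\cS$, hence split. Thus $T\oplus S'$ and $T'\oplus S$ differ by an invertible matrix. Apply Remark~\ref{rmk:GL} and Example~\ref{ex:hyp}.
\end{proof}

\section{Non-unimodular forms on curves}\label{sec:curves}

\subsection{Quasi-hermitian lattices}

In this section $d=3$. Fix a finite set of prime ideals $\mathfrak p\subset R$ with $\dim R/\mathfrak p=1$, stable under the involution, and let $I$ be their intersection. Let $\cO$ be the normalization of $R/I$ in its total ring of fractions $K$. It is a product of Dedekind domains, finite over $R$, and $K$ is a product of global function fields. In particular, $\cO$ has a finite class group and finitely many ideals of each finite index.

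The involution extends to $\cO$ and $K$. It does not act as the identity on any factor of $K$, because the equations $x_i=x_i^{-1}$ have only finitely many solutions. Hence $K$ is a quadratic \'etale algebra over its fixed ring $K^+$.

A \textbf{lattice} is a finitely generated projective $\cO$-module; its rank may vary between components. Since $R/I$ and $\cO$ have the same ring of fractions, $R$-linear maps between lattices are $\cO$-linear. By Proposition~\ref{prop:complexes}, $N\mapsto N[-1]$ is therefore a fully faithful functor from lattices to $\cS$.

\begin{lem}\label{lem:dictionary}
There is an ideal $\mathfrak a=\overline{\mathfrak a}$ of finite index in $\cO$ with the following property. For every lattice $N$ there is a natural isomorphism
\begin{equation}
N[-1]^*\cong N^\#[-1],\qquad N^\#:=\Hom_\cO(\overline N,\mathfrak a),
\end{equation}
under which the adjoint of every $\theta\in\cF(N[-1])$ is a hermitian form $h:N\times N\to\mathfrak a$.
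\end{lem}
\begin{proof}
A nonzero lattice is a Cohen--Macaulay $R$-module of dimension one, so $\Ext^j_R(\overline N,R)=0$ for $j\neq2$. The module $\omega=\Ext^2_R(\overline\cO,R)$ is a canonical module of the regular ring $\cO$, so it is invertible \cite[Section 3.3]{BrunsHerzog}. We identify $\omega$ with $\Hom_\cS(\cO[-1],\cO[-1]^*)$. It thereby carries the antilinear involution $\dagger$.

View elements $u\in N$ as maps $\cO\to N$. Restriction along them gives a natural map $\Ext^2_R(\overline N,R)\to\Hom_\cO(\overline N,\omega)$. It is an isomorphism for $N=\cO$, and hence for all lattices by additivity. Under it, a morphism $\chi:N[-1]\to N[-1]^*$ corresponds to the form $h_\chi(u,v)=u^*\chi v\in\omega$. Naturality of $\dagger$ gives $h_{\chi^\dagger}(u,v)=h_\chi(v,u)^\dagger$. Adjoints satisfy $\chi=-\chi^\dagger$, so their forms are hermitian with respect to the involution $-\dagger$ of $\omega$.

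By Hilbert's Theorem 90, $\omega\otimes_\cO K$ has a generator fixed by $-\dagger$. It identifies $(\omega,-\dagger)$ with a fractional ideal $\mathfrak a=\overline{\mathfrak a}$ carrying the involution of $K$. Rescaling the generator by a unit of $K^+$, we arrange that $\mathfrak a\subset\cO$.
\end{proof}

The following definition is modeled on the quasi-symplectic modules of \cite{RY24,RY25}.

\begin{defn}
A \textbf{quasi-hermitian lattice} is a lattice $N$ with a hermitian form $h:N\times N\to\mathfrak a$ such that the induced map $N\to N^\#$ is injective and its cokernel $E_N$ is finite. It is \textbf{unimodular} if $E_N=0$.
\end{defn}

\subsection{Witt decomposition for quasi-hermitian lattices}

We now show that a bound on $E_N$ leaves only finitely many building blocks, however large the rank. We use the invariant factor theorem over a Dedekind domain: if $V\subset V'$ are lattices and $V'/V$ is finite, then $V'=\bigoplus J_i$ and $V=\bigoplus\mathfrak b_iJ_i$ for some rank one lattices $J_i$ and ideals $\mathfrak b_i$. At most $\log_2[V':V]$ of the ideals $\mathfrak b_i$ are proper.

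\begin{thm}\label{thm:Witt}
For every $c$ there is a finite list of quasi-hermitian lattices with the following property. Every quasi-hermitian lattice with $|E_N|\leq c$ is an orthogonal sum of one member of the list and of unimodular members of the list, repetitions allowed.
\end{thm}
\begin{proof}
The problem decomposes over the orbits of the involution on the factors of $\cO$, so we may assume that there is one orbit.

Suppose first that $\cO=\cO_1\times\cO_2$, with the factors exchanged. Then $N=N_1\oplus N_2$, both summands are isotropic, and $h$ is determined by an inclusion $N_2\subset N_1^\#$ of index at most $c$. The invariant factor theorem expresses $N$ as the orthogonal sum of the lattices $J_i^\#\oplus\mathfrak b_iJ_i$. Each of them is determined by $\mathfrak b_i$ and the ideal class of $J_i$, so there are finitely many possibilities. All but at most $\log_2c$ of the summands are unimodular, which proves the claim.

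Now let $\cO$ be a domain and let $r$ be the rank of $N$. The function $h(v,v)$ is a quadratic form in $2r$ variables over the $C_2$ field $K^+$, so it has a nontrivial zero if $r\geq3$ \cite{Lang}. Passing to $v^\perp/Kv$ and repeating, we find a totally isotropic subspace of $N\otimes K$ of dimension at least $(r-2)/2$. Its intersection $U$ with $N$ is a direct summand of $N$.

Assume that $r>2\log_2c+2$. The restriction $N^\#\to U^\#$ is surjective, so the image of $N$ in $U^\#$ has index at most $c$. The rank of $U$ exceeds $\log_2c$, so one of the invariant factors is trivial. Thus $U$ has a rank one summand $U_1$ such that $N\to U_1^\#$ is surjective. Let $W\subset N$ be the image of a section of this map. The form vanishes on $U_1\times U_1$ and pairs $U_1$ perfectly with $W$, so $U_1\oplus W$ is unimodular. It is therefore an orthogonal summand of $N$, and its complement has the same defect $E_N$.

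Repeating this step, we write $N$ as a sum of unimodular lattices of rank two and one lattice of rank at most $2\log_2c+2$. There are finitely many of these by Proposition~\ref{prop:finite} in Appendix~\ref{app:finite}.
\end{proof}

\section{Stabilizer codes under renormalization}

\subsection{Lattices of charges}\label{sec:charges}

Let $C$ be a code with $d=3$ and $n=p$, regarded also as a perfect form object. We apply Section~\ref{sec:curves} to the set of primes of dimension one in the support of $Q^0$, which we call the \textbf{charge curve}. It is stable under the involution, because $C\cong C^*$ in $\cD$ and $Q^1$ is finite. By \eqref{eq:Frob}, all the codes $C(p^k)$ have the same charge curve. If $Q^0$ is finite, the curve is empty and all lattices below are zero.

If $N$ is a lattice, so is $N(p)$, with $a\in\cO$ acting as $a^p$. Its rank on each component is $p$ times that of $N$, since a global function field has degree $p$ over its subfield of $p$-th powers.

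We call an object of $\cD$ \textbf{finite} if its cohomology is a finite set. Duals and extensions of finite objects are finite. The group of morphisms between a finite object and any object of $\cD$, in either direction, is finite, being a finitely generated module with finite support.

\begin{lem}\label{lem:lattice}
For some $k_0$ there exist a lattice $N$ and a morphism $\iota:N[-1]\to C(p^{k_0})$ with finite cone. The pullback of $\Omega$ along $\iota$ makes $N$ quasi-hermitian.
\end{lem}
\begin{proof}
By \eqref{eq:Frob}, for large $k_0$ the module $Q=Q^0(p^{k_0})$ is annihilated by the radical $I'$ of the annihilator of $Q^0$. Note that $I/I'$ is finite. Let $Q_{\mathrm f}$ be the largest finite submodule of $Q$. By prime avoidance, some $s\in R$ annihilates $Q_{\mathrm f}$ and lies in no prime of the charge curve. Then $Q'=sQ\cong Q/Q_{\mathrm f}$ has finite index in $Q$ and no nonzero finite submodule. In particular $IQ'=0$, and $Q'$ is a torsion-free $R/I$-module.

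Let $\mathfrak c$ be the conductor of $\cO$ into $R/I$. Then $N=\mathfrak cQ'$ is a lattice of finite index in $Q$. Since $Q$ is the lowest cohomology of $C(p^{k_0})$, we have morphisms
\begin{equation}
N[-1]\longrightarrow Q[-1]\longrightarrow C(p^{k_0}).
\end{equation}
The cone of their composite $\iota$ has cohomology $Q/N$ and $Q^1(p^{k_0})$, in degrees one and two. It is finite by Proposition~\ref{prop:dim}. Hence $\iota^*\widehat\Omega\iota$ has finite cone as well. That is, $N\to N^\#$ has finite kernel and cokernel, and a finite submodule of a lattice is zero.
\end{proof}

\begin{prop}\label{prop:generation}
There exist perfect form objects $Y_1,\dots,Y_a$ and $Z_1,\dots,Z_b$, with each $Z_j$ a lattice placed in degree one, such that for every $k\geq k_0$
\begin{equation}\label{eq:generation}
C(p^k)\cong Y_{i(k)}\oplus\bigoplus_{j=1}^bZ_j^{\oplus m_j(k)}
\end{equation}
for some index $i(k)$ and multiplicities $m_j(k)\geq0$.
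\end{prop}
\begin{proof}
Coarse-graining $\iota$ gives morphisms $\iota_k:N_k[-1]\to C(p^k)$, where $N_k=N(p^{k-k_0})$. Coarse-graining is exact, commutes with duality, and preserves underlying sets. Therefore neither $|E_{N_k}|$ nor the size of the cohomology of the cone $D_k$ of $\iota_k$ depends on $k$. There are finitely many $R$-modules of a given finite size, and finitely many classes in $\Ext^2$ between two of them. Hence the $D_k$ fall into finitely many isomorphism classes.

By Theorem~\ref{thm:Witt}, $N_k=N_k'\oplus N_k''$, where $N_k'$ belongs to a finite list and $N''_k$ is a sum of unimodular lattices from that list. By 3.\ in Lemma~\ref{lem:forms}, the pullback of $\Omega$ in $\cF(N_k[-1])$ decomposes accordingly. By 2.\ in the same lemma, the summands fall into finitely many classes also as form objects. Let $Z_1,\dots,Z_b$ represent the summands which occur in the $N_k''[-1]$.

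Lemma~\ref{lem:split} gives $C(p^k)\cong N_k''[-1]\oplus Y$ for a perfect form object $Y$ depending on $k$. Since $N_k'$ is orthogonal to $N''_k$, the map $\iota_k$ is the direct sum of the identity of $N_k''[-1]$ and a morphism $\iota':N_k'[-1]\to Y$. Thus there is a distinguished triangle
\begin{equation}
N_k'[-1]\xrightarrow{\ \iota'\ }Y\longrightarrow D_k\longrightarrow N_k'.
\end{equation}
The group $\Hom_\cD(D_k,N_k')$ is finite. As $k$ varies, there are therefore finitely many possibilities for $Y$ together with $\iota'$, up to isomorphism.

It remains to count the forms on $Y$. The map
\begin{equation}
\Hom_\cD(Y,Y^*)\longrightarrow\Hom_\cD(N_k'[-1],N_k'[-1]^*),\qquad\chi\mapsto\iota'^*\chi\iota',
\end{equation}
has finite kernel, because $\iota'$ and $\iota'^*$ have finite cones. The adjoint of the form on $Y$ is sent to the given hermitian form on $N'_k$, so it has finitely many possible values. By 2.\ in Lemma~\ref{lem:forms}, so does the form itself.
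\end{proof}

\subsection{Dimension three: bifurcation}\label{sec:bifurcation}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $C$ be a code with $d=3$ and prime $n=p$. There exist integers $\ell,e\geq1$ and a CSS code $B$ such that
\begin{equation}
C(\ell p^e)\approx C(\ell)\oplus B,\qquad B(p)\approx B^{\oplus p}.
\end{equation}
One can take $B=H(M(m)[-1])$, where $m\geq1$ and $M$ is a lattice such that $M\oplus M^\#$ has positive rank on every component of the charge curve. In particular, this $B$ is equivalent to a trivial code if and only if $Q^0$ is finite.
\end{thm}
\begin{proof}
We first obtain the relations up to a Clifford QCA. Let $\eta$ be the order of the class group of $\cO$. Pass to an infinite set of exponents $k$ on which $i(k)$ and all residues $m_j(k)\bmod8\eta$ in \eqref{eq:generation} are constant, and each $m_j(k)$ is either constant or positive and increasing. Take $k<k'$ in this set. Then $m_j(k')=m_j(k)+8\eta t_j$ with $t_j\geq0$, and $m_j(k)\geq1$ whenever $t_j>0$. Repeated use of 2.\ in Lemma~\ref{lem:split} gives
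\begin{equation}
C(p^{k'})\cong C(p^k)\oplus\bigoplus_jH(Z_j)^{\oplus4\eta t_j}=C(p^k)\oplus H(M_0[-1]),
\end{equation}
where $M_0$ is the direct sum of $\eta$ copies of some lattice. Put $A=C(p^k)$, $q=p^{k'-k}$ and $B_0=H(M_0[-1])$. By 1.\ in Proposition~\ref{prop:lift},
\begin{equation}\label{eq:upToQCA}
A(q)\simeq A\oplus B_0.
\end{equation}
At each prime of the charge curve, the charge module of $A(q)$ is $q$ times as long as that of $A$. Hence $M_0\oplus M_0^\#$, the charge module of $B_0$, has positive rank there.

By Steinitz's theorem, the direct sum of $\eta$ copies of a lattice is free on each component. This applies to $M_0(p)$ and to $M_0^{\oplus p}$, which have the same ranks and are therefore isomorphic. By 2.\ in Proposition~\ref{prop:lift},
\begin{equation}\label{eq:B0}
B_0(p)\approx B_0^{\oplus p}.
\end{equation}

Finally we replace the QCA by a circuit. Let $\alpha$ be a Clifford QCA realizing \eqref{eq:upToQCA}. Its coarse-graining $\alpha_s$ by $q^s$ realizes
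\begin{equation}
A(q^{s+1})\simeq A(q^s)\oplus B_0(q^s).
\end{equation}
We extend each $\alpha_s$ by the identity on further qudits and reorder qudits within the unit cell as needed. Two of the products $\alpha_0\alpha_1\cdots\alpha_{s-1}$ have the same class in the finite group of Theorem~\ref{thm:QCA}. Thus $\beta=\alpha_i\cdots\alpha_{j-1}$ has trivial class for some $i<j$. It realizes
\begin{equation}
A(q^j)\simeq A(q^i)\oplus H(M[-1]),\qquad M=\bigoplus_{s=i}^{j-1}M_0(q^s).
\end{equation}
After coarse-graining by some $m$, $\beta$ is a product of circuits and shifts. By Remark~\ref{rmk:GL}, the first relation of the theorem holds with $\ell=p^kq^im$, $p^e=q^{j-i}$ and $B=H(M(m)[-1])$. The second follows from \eqref{eq:B0}, since $B$ is a sum of coarse-grainings of $B_0$.
\end{proof}

With $q=p^e$ and $A=C(\ell)$, the theorem gives $A(q)\approx A\oplus B$ and $B(q)\approx B^{\oplus q}$. These are Haah's relations \eqref{eq:Haah} with $2$ replaced by $q$. Read backwards, the two circuits form an exact scale-invariant branching MERA, as in \cite{Haah14}. If $Q^0$ is finite, $A$ is an ordinary fixed point.

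\begin{cor}
Let $k_C(s)$ be the number of qudits encoded by $C$ on the periodic lattice $(\ZZ/s\ZZ)^3$. With $\ell$, $q=p^e$ and $B$ as above, for all $s\geq1$ and $j\geq0$,
\begin{equation}
k_C(\ell q^js)=k_C(\ell s)+\frac{q^j-1}{q-1}\,k_B(s).
\end{equation}
\end{cor}
\begin{proof}
The function $k_C$ is additive in $C$, invariant under $\approx$, and satisfies $k_{C(m)}(s)=k_C(ms)$. Iterate the two relations.
\end{proof}

We call a prime of the charge curve \textbf{planar} if it contains $x^\lambda-1$ for all $\lambda$ in some rank two subgroup of $\ZZ^3$. A \textbf{planon} is an element of $Q^0$ which is fixed by such a subgroup and generates an infinite submodule. The support of that submodule contains a planar prime.

\begin{cor}\label{cor:foliated}
In Theorem~\ref{thm:main} one can choose $B$ so that the following hold.
\begin{enumerate}
\item For every planon, $B$ has as a summand, up to $\approx$, a stack of two-dimensional toric codes parallel to its plane of mobility.
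\item If all primes of the charge curve are planar, $B$ is circuit equivalent to a sum of such stacks.
\end{enumerate}
\end{cor}
\begin{proof}
After a preliminary coarse-graining, every planar prime has the form $\mathfrak p_\Gamma=(x^\lambda-1\mid\lambda\in\Gamma)$, with $\Gamma$ a rank two direct summand of $\ZZ^3$. This ideal is stable under the involution, and $R/\mathfrak p_\Gamma\cong\FF_p[t^{\pm1}]$ is a factor of $\cO$. The corresponding part of $M$ is a nonzero free $R/\mathfrak p_\Gamma$-module, and so is its coarse-graining. If $\lambda,\mu$ is a basis of $\Gamma$, then $(R/\mathfrak p_\Gamma)[-1]$ is represented by the Koszul complex of $x^\lambda-1$, $x^\mu-1$. Its hyperbolic object is the toric code on every lattice plane parallel to $\Gamma$.
\end{proof}

\begin{exmp}
The charge curve of the X-cube model consists of the three lines $x_i=x_j=1$, $i\neq j$; see the presentation of $Q^0$ in \cite{RY25}. Corollary~\ref{cor:foliated} shows that its foliated flow \cite{SSWC} is shared, after coarse-graining, by every code with this charge curve.
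\end{exmp}

\begin{remark}
The initial coarse-graining cannot be omitted. If $C$ is a summand of $C(p^e)$, it is a summand of $C(p^{ej})$ for all $j$. Then $Q^0$ has a radical annihilator, by the first step in the proof of Lemma~\ref{lem:lattice}. This fails for $H(M[-1])$ with $M=R/((x_1-1)^2,x_2-1)$.
\end{remark}

\subsection{Boundary operators and limit cycles}\label{sec:boundary}

Modulo CSS codes, Theorem~\ref{thm:main} says that the flow with scale factor $p$ becomes periodic. We now use the bulk-boundary correspondence to show that the period need not be one. Write $R=R_\partial[z^{\pm1}]$, where $R_\partial=\FF_p[x^{\pm1},y^{\pm1}]$.

We need the following from \cite[Sections 3.2 and 4.1]{RY25}. A quasi-symplectic module is an $R_\partial$-module with an alternating form whose radical is zero. These modules define a Witt group $W(R_\partial)$, in which a class is zero exactly when the module has a Lagrangian submodule, and the inverse is given by negating the form. A submodule $N$ with $N^\perp\subset N$ yields a module $N/N^\perp$ in the same class. For a code $C$, let $P_{\geq r}$ be the (infinitely generated) $R_\partial$-module of operators supported at heights $\geq r$, and let $L_{\geq r}=L\cap P_{\geq r}$. Then the boundary operator module
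\begin{equation}
P_\partial=L_{\geq0}^\perp/L_{\geq0},
\end{equation}
with the orthogonal complement taken in $P_{\geq0}$, is quasi-symplectic. We denote its class by $\partial C$. The construction is additive and commutes with coarse-graining.

\begin{lem}\label{lem:boundary}
\begin{enumerate}
\item If $C\approx C'$, then $\partial C=\partial C'$.
\item If $C$ is CSS, then $\partial C=0$.
\item If $p\equiv3\pmod4$, then $\partial(C(p))=-\partial C$.
\end{enumerate}
\end{lem}
\begin{proof}
1. Trivial codes have $P_\partial=0$, so assume that $L'=\gamma L$ for a circuit $\gamma$. Keeping only the gates supported at heights $\geq0$ gives an $R_\partial$-linear symplectic automorphism of $P_{\geq0}$. It agrees with $\gamma$ on $P_{\geq r}$ for large $r$. Put $J=\gamma L_{\geq r}\subset L'_{\geq0}$. Taking complements in $P_{\geq0}$, we have $J^\perp/J\cong L_{\geq r}^\perp/L_{\geq r}$. This is the orthogonal sum of a standard symplectic module and a translate of $P_\partial$, so its class is $\partial C$. Its submodule $N=(L'_{\geq0})^\perp/J$ has $N^\perp=L'_{\geq0}/J$, and $N/N^\perp$ is the boundary module of $C'$.

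2. The module $P_\partial$ is the direct sum of its $X$ and $Z$ parts. Both are isotropic, hence Lagrangian.

3. Lagrangian submodules correspond to Lagrangian subspaces over $F=\FF_p(x,y)$, so we may compute over $F$. There the form is a sum of rank one forms $\langle a\rangle$ with $\overline a=-a$. Rescaling the basis vector by $a^{(p-1)/2}$ gives $\langle a\rangle\cong\langle-a^p\rangle$. By \eqref{eq:Frob},
\begin{equation}
\tau_p(-a^p\,\overline uv)=-a\,\tau_p(\overline uv).
\end{equation}
The monomials $x^iy^j$ with $0\leq i,j<p$ are orthonormal for $\tau_p(\overline uv)$, so $\langle a\rangle(p)\cong\langle-a\rangle^{\oplus p^2}$. The dot product on $\FF_p^4$ is hyperbolic, so four copies of any form have class zero. Finally, $p^2\equiv1\pmod4$.
\end{proof}

\begin{thm}\label{thm:cycle}
Let $p\equiv3\pmod4$ and $f=x+y+y^2$. The vector
\begin{equation}
\sigma=(1+z,\ \overline f+zf)\in R^2
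\end{equation}
generates a code $C$ with $2\,\partial(C(\ell))\neq0$ for every $\ell\geq1$. Consequently, if $C(\ell p^e)\approx C(\ell)\oplus B$ with $B$ a CSS code, then $e$ is even.
\end{thm}
\begin{proof}
The entries of $\sigma$ are coprime and $\overline\sigma=z^{-1}\sigma$, so $L=R\sigma$ is Lagrangian. Write $\sigma=\overline w+zw$ with $w=(1,f)$. Then $L_{\geq0}=R_\partial[z]\sigma$. If $\sum_{j=0}^rv_jz^j$, with $v_j\in R_\partial^2$, lies in $L_{\geq0}^\perp$, then $\Omega(\overline w,v_r)=0$, that is, $v_r\in R_\partial w$. For $r\geq1$ we can remove the top term by subtracting a multiple of $z^{r-1}\sigma$. Hence $P_\partial$ is freely generated by $w$, and
\begin{equation}
\Omega(w,w)=\delta:=f-\overline f.
\end{equation}

We have $x\delta=x^2+cx-1$ with $c=y+y^2-y^{-1}-y^{-2}$. A root of this polynomial in $\overline{\FF}_p(y)$ would be a unit of $\overline{\FF}_p[y^{\pm1}]$, and $c$ would have at most two terms. So the curve $\delta=0$ is absolutely irreducible. Let $\kappa$ be its function field, on which the involution acts nontrivially. The point $(1,1)$ is a smooth rational point of the curve, fixed by the involution. If $a\overline a=-1$ in $\kappa$, then $a$ is a unit at this point and its value is a square root of $-1$ in $\FF_p$, which is impossible. Thus, if $\nu$ is the norm form of $\kappa$ over its fixed field, $\nu\oplus\nu$ is anisotropic.

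By 3.\ in Lemma~\ref{lem:boundary}, we may assume that $p\nmid\ell$. No substitution $(x,y)\mapsto(\zeta x,\xi y)$ other than the identity multiplies $\delta$ by a scalar. Therefore the Galois cover $(x,y)\mapsto(x^\ell,y^\ell)$ maps the curve birationally onto its image. It follows that $\mathfrak q=\phi_\ell^{-1}(\delta R_\partial)$ has residue field $\kappa$, and that
\begin{equation}
P_\partial(\ell)^*/P_\partial(\ell)\cong(R_\partial/\delta)(\ell)
\end{equation}
has length one at $\mathfrak q$.

Multiply the form on $P_\partial(\ell)$ by $x-\overline x$, a unit at $\mathfrak q$, to obtain a hermitian form $h$. The discrete valuation ring $(R_\partial)_{\mathfrak q}$ is unramified over its fixed ring, so $h$ can be diagonalized over it. One diagonal entry has valuation one and the others are units. Consider $h(v,v)$ as a quadratic form over the fixed field of $F$. Its image under the second residue homomorphism of Witt groups \cite[Chapter IV, \S1]{MilnorHusemoller} is a nonzero scalar multiple of $\nu$. Since $\nu\oplus\nu$ is anisotropic, $h\oplus h$ has no Lagrangian subspace. This proves the first claim.

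For the second, Lemma~\ref{lem:boundary} gives $(-1)^e\,\partial(C(\ell))=\partial(C(\ell))$.
\end{proof}

In particular, no $P_\partial(\ell)$ in this example has a Lagrangian submodule, so the code admits no periodic Lagrangian boundary condition on this half-space. The argument says nothing about qubits, and we leave the following refinement of Theorem~\ref{thm:main} open.

\begin{quest}
Can one always take $e=1$ when $p=2$?
\end{quest}

\subsection{Codes with infinitely many branches}\label{sec:counter}

Components of a curve meet in finitely many points, so the data gluing them together is finite. Surfaces can be glued along a line, with a cross-ratio that varies along it. We show that coarse-graining then produces indecomposable pieces of unbounded size. The linear algebra comes from the four subspace problem \cite{GelfandPonomarev}.

Let $d\geq3$ and $R=\FF_p[x_1^{\pm1},\dots,x_{d-1}^{\pm1},t^{\pm1}]$. Choose pairwise non-proportional primitive vectors $\nu_1,\dots,\nu_4\in\ZZ^{d-1}$. The map $x^\lambda\mapsto s^{\nu_i\cdot\lambda}$ presents $R_i=\FF_p[s^{\pm1},t^{\pm1}]$ as $R/\mathfrak p_i$, with four distinct primes $\mathfrak p_i$. Let $\epsilon:R_i\to\FF_p[t^{\pm1}]$ be evaluation at $s=1$. We define a module of Krull dimension two:
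\begin{equation}\label{eq:M}
M=\Big\{(r_i)\in\bigoplus_{i=1}^4R_i\ \Big|\ \epsilon r_3=\epsilon r_1+\epsilon r_2,\quad\epsilon r_4=\epsilon r_1+t\,\epsilon r_2\Big\}.
\end{equation}

\begin{lem}\label{lem:four}
Given a finite list of $R$-modules, there are only finitely many $m$ such that $M(m)$ is a direct summand of a finite direct sum of modules from the list.
\end{lem}
\begin{proof}
Regard $k=\FF_p(t)$ as an $R$-algebra via $x_j\mapsto1$. For a module $Y$, let $Y_i$ be its image in $Y\otimes_R\Frac(R_i)$, and let $V_i=Y_i\otimes_Rk$. Let $W$ be the image of $Y\otimes_Rk$ in $\bigoplus V_i$. Put $V_i'=V_i/(W\cap V_i)$, and let $W'$ be the image of $W$ in $\bigoplus V_i'$. The four maps $W'\to V_i'$ form a finite-dimensional quiver representation $\Phi(Y)$ over $k$, and $\Phi$ is an additive functor.

Take $Y=M(m)$. The module $R_i(m)$ is free over $R/\mathfrak p_i$. The projection $Y\to R_i(m)$ is onto and its kernel vanishes at $\mathfrak p_i$, so $Y_i=R_i(m)$. The map $\epsilon$ induces a surjection from $V_i$ onto $k_m$, the field $\FF_p(t)$ regarded as an extension of $k$ of degree $m$ via $t\mapsto t^m$. Since $M$ contains $\bigoplus_i\ker\epsilon$, the space $W$ is the full preimage of
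\begin{equation}
W_m=\{(a,\,b,\,a+b,\,a+tb)\mid a,b\in k_m\}\subset k_m^4.
\end{equation}
This space meets each of the four summands trivially. Hence $V_i'=k_m$ and $W'=W_m$.

An endomorphism of $\Phi(Y)$ is a quadruple of $k$-linear maps $g_i$ of $k_m$ preserving $W_m$. The third coordinate forces $g_1=g_2=g_3$. The fourth forces $g_4=g_1$ and $g_1t=tg_1$. So the endomorphism ring is the field $k_m$, and $\Phi(M(m))$ is indecomposable with $\dim_kV_1'=m$. If $M(m)$ is a summand of a sum of modules from the list, the Krull--Schmidt theorem makes $\Phi(M(m))$ a summand of $\Phi$ of one of them. This bounds $m$.
\end{proof}

\begin{thm}\label{thm:counter}
Suppose that $n=p$ and $d\geq4$, or that $n=p^2$ and $d\geq3$. There is a CSS code $C$ such that, for any finite list of codes, only finitely many $C(m)$ are equivalent under $\simeq$ to direct sums of codes from the list. In particular, there are no $\ell\geq1$, $q\geq2$, $b\geq0$ and no code $B$ with $C(\ell q)\simeq C(\ell)\oplus B$ and $B(q)\simeq B^{\oplus b}$.
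\end{thm}
\begin{proof}
If $n=p$ and $d\geq4$, then $M[-1]$ is admissible and we take $C=H(M[-1])$. The module $Q^0$ is additive and invariant under $\simeq$, and for $C(m)$ it has $M(m)$ as a summand. Apply Lemma~\ref{lem:four}.

If $n=p^2$, lift a presentation matrix of $M$ to a map $\psi:G_1\to G_0$ of free modules over the Laurent ring with coefficients in $\ZZ_{p^2}$. On $G=G_0\oplus G_1$ consider
\begin{equation}
D=\begin{pmatrix}p&\psi\\0&-p\end{pmatrix}.
\end{equation}
Then $D^2=0$. If $D(a,b)=0$, then $b=-pb'$, and $(a,b)-D(0,b')$ has the form $(pa',0)=D(a',0)$. So $\ker D=\im D$, and in the same way $\ker D^*=\im D^*$. Hence $L=\im D\oplus\im D^*$ is Lagrangian in $P=G\oplus G^*$ and defines a CSS code $C$.

The module $(P/L)\otimes\FF_p$ is additive, commutes with coarse-graining, and is preserved by Clifford QCAs. For trivial codes it is free over $R$. For $C$ it has the summand $M\oplus G_1/pG_1$, the cokernel of $D$ modulo $p$. Apply Lemma~\ref{lem:four}, with $R$ added to the list.

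The last claim follows because the two relations would express every $C(\ell q^j)$ in terms of $C(\ell)$ and $B$.
\end{proof}

\begin{remark}
For $d\geq4$ the proof uses only the module $Q^0$ of point-like charges, so it applies to any notion of equivalence which preserves that module. The example with $n=p^2$ concerns Clifford equivalence, and we make no claim about more general gates.
\end{remark}

\appendix

\section{Hermitian lattices of bounded rank}\label{app:finite}

This appendix supplies the finiteness used in Theorem~\ref{thm:Witt}. It is a function field version of Hermite's classical theorem, and we include a proof that is valid in all characteristics. We keep the notation of Section~\ref{sec:curves}, assume that $\cO$ is a domain, and write $\cO^+$ for its fixed ring.

\begin{prop}\label{prop:finite}
For given $r$ and $c$, there are finitely many isometry classes of quasi-hermitian lattices of rank $r$ with $|E_N|\leq c$.
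\end{prop}
\begin{proof}
Below, ``bounded'' means bounded in terms of $\cO$, $\mathfrak a$, $r$ and $c$. A sublattice $N_0\subset N$ of finite index has $|E_{N_0}|=[N:N_0]^2|E_N|$. Since the class group is finite, every lattice has a free sublattice of bounded index.

We claim that for $r\geq1$ there is a finite set $\Sigma\subset\cO\setminus\{0\}$, independent of $N$, such that $h(v,v)\in\Sigma$ for some $v\in N$. This implies the proposition by induction on $r$. Indeed, $N_0=\cO v\oplus v^\perp$ contains $h(v,v)N$, so it has bounded index. Hence $v^\perp$ has bounded defect, and there are finitely many possibilities for $N_0$. The lattice $N$ lies between $N_0$ and $N_0^\#$, and its form is determined by that of $N_0$.

Suppose first that $N$ has an isotropic rank one summand $U$. Choose $u\in U$ with $[U:\cO u]$ bounded. The image of $N$ in $U^\#$ has index at most $c$, so the ideal $h(u,N)$ has bounded index in $\cO$. There are finitely many such ideals, so they all contain a fixed nonzero $b\in\cO^+$. Choose $v$ with $h(u,v)=b$. For $a\in\cO$,
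\begin{equation}
h(v+au,v+au)=h(v,v)+b(a+\overline a).
\end{equation}
The elements $b(a+\overline a)$ form a nonzero ideal of $\cO^+$, which has finite index. It suffices to put in $\Sigma$ a nonzero representative of each of its cosets.

Otherwise $h(v,v)\neq0$ for all $v\neq0$. We may replace $N$ by a free sublattice of bounded index. Let $\Delta$ be the Gram determinant of a basis; then $\cO/\Delta$ has bounded size. Gram--Schmidt orthogonalization gives an orthogonal basis $e_i$ of $N\otimes K$, related to the first by a matrix of determinant one. The elements $a_i=h(e_i,e_i)\in K^+$ have product $\Delta$.

Let $S$ be the finite nonempty set of places of $K$ which do not come from $\cO$. For $w\in S$ put $n_{iw}=\lceil-w(a_i)/2\rceil$. Extend $N$ to a vector bundle on the complete curve of $K$, with stalk at $w$ consisting of the vectors $\sum c_ie_i$ with $w(c_i)\geq n_{iw}$. Measuring degrees over $\FF_p$ and using the product formula, we find that its degree is
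\begin{equation}
-\sum_{i,w}n_{iw}\deg w\ \geq\ -\frac12\dim_{\FF_p}(\cO/\Delta)-\frac r2\sum_{w\in S}\deg w.
\end{equation}
By the Riemann--Roch inequality, for some bounded $m$ there is a nonzero $v=\sum c_ie_i\in N$ with $w(c_i)\geq n_{iw}-m$ for all $i$ and $w\in S$. The involution permutes $S$ and fixes the $a_i$, so the same inequalities hold for $\overline{c_i}$. Therefore $h(v,v)=\sum a_i\overline{c_i}c_i$ has valuation at least $-2m$ at every $w\in S$. Only finitely many elements of $\cO$ have this property, and we put the nonzero ones in $\Sigma$.
\end{proof}

\end{document}
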